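# Blow-up is the only obstruction to exact controllability of semilinear waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the wave equation with an energy-subcritical power-like nonlinearity of either sign, controlled from a region that satisfies the geometric control condition in time $T$. We prove that two states can be joined in time $T$ if and only if blow-up can be avoided forward from the first and backward from the second. In particular, the defocusing equation is exactly controllable for arbitrarily large data in the same time as the linear equation. For power-like nonlinearities, this answers questions of Zhang–Zuazua and Dehman–Lebeau–Zuazua.

## 1. Introduction

Let $M$ be a smooth compact connected Riemannian manifold of dimension $d\ge1$, with possibly empty boundary, and let $\omega\subset M$ be open. We consider real solutions of
$$
\partial_t^2u-\Delta u+f(u)=1_\omega\, g,\qquad u|_{\partial M}=0, \tag{1}
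$$
with state $u[t]=(u(t),\partial_tu(t))$ in $\mathcal H=H^1_0(M)\times L^2(M)$.

As usual, we assume that no geodesic has contact of infinite order with $\partial M$. A *ray* is a unit-speed generalized geodesic. The geometric control condition is:

**(GCC)** Every ray meets $\omega$ at some time in $(0,T)$.

Put $G(s)=|s|^{p-1}s$. Our hypothesis on the nonlinearity is:

**(F)** $f\in C^1(\mathbb R)$, $|f'(s)|\le C(1+|s|^{p-1})$, and $f(s)/G(s)\to\kappa\neq0$ as $|s|\to\infty$, where $1<p<p_d$.

Here $p_1=p_2=\infty$, $p_3=5$, $p_4=3$, and $p_d=d/(d-2)$ for $d\ge5$. For $d\le4$ this is the whole energy-subcritical range.

A *trajectory* on a compact interval $I$ is a solution
$$u\in C(I;H^1_0)\cap C^1(I;L^2)\cap L^p(I;L^{2p})$$
of (1) for some $g\in L^2(I\times\omega)$.

### The problem and previous results

When $f=0$, (GCC) implies that any two states are joined by a trajectory on $[0,T]$ [BLR]. Exact controllability for nonlinearities of power growth is the subject of an open problem of Zhang and Zuazua [ZZ]. For defocusing equations, Dehman, Lebeau and Zuazua [DLZ] asked whether the control time can be chosen independently of the data. This question is recalled as open for $f(u)=u^3$ in [CKX].

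To my knowledge, the best previous results are the following.

* **Arbitrary data, fixed time.** Only nearly linear $f$ were covered. For $d=1$, Zuazua [Z] allows $f=o(|s|\log^2|s|)$, with a refinement by iterated logarithms in [CKL]. Zuazua also shows that blow-up can prevent controllability. In higher dimensions, logarithmic growth is treated under geometric hypotheses stronger than (GCC) [FYZ, CLM].
* **Defocusing powers, time depending on the data.** See [DLZ], Laurent [L] for the critical case, and Joly–Laurent [JL1, JL2]. The results of [JL1, JL2] under (GCC) alone require analytic $f$, as do the optimal-time observability estimates of Laurent–Loyola [LL].
* **Powers, fixed time, restricted data.** Dehman–Lebeau [DL] treat data with small low frequencies. Perrin [P] proves local controllability near partially analytic solutions.
* **Steady states without a sign condition.** For $d=1$ and boundary control, Coron–Trélat [CT] join steady states in the same connected component, in large time.

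### New results

**Theorem 1.** *Assume (GCC) and (F), and let $U_0,U_1\in\mathcal H$. The following are equivalent.*

*(i) There is a trajectory on $[0,T]$ with $u[0]=U_0$ and $u[T]=U_1$.*

*(ii) There is a trajectory on $[0,T]$ starting at $U_0$, and there is a trajectory on $[0,T]$ ending at $U_1$.*

*If $d\ge2$, they are also equivalent to:*

*(iii) There is a trajectory on $[0,T/2]$ starting at $U_0$, and there is a trajectory on $[T/2,T]$ ending at $U_1$.*

**Corollary 2.** *Assume (GCC) and (F). If $\kappa>0$, any two states in $\mathcal H$ can be joined in time $T$. If $\kappa<0$, the same holds for any two states lying on global solutions of the uncontrolled equation, in particular for any two steady states.*

For example, $u_{tt}-u_{xx}+u^3=1_{(l_1,l_2)}g$ on $(0,1)$ is globally exactly controllable in every time $T>2\max(l_1,1-l_2)$.

The geometric hypothesis is sharp, up to the usual distinction between $\omega$ and $\overline\omega$.

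**Proposition 3.** *Assume (F). If some ray avoids $\overline\omega$ throughout $[0,T]$, then the set of states reachable at time $T$ from any given state is meagre in $\mathcal H$.*

We do not treat the critical exponent, or nonlinearities that are not asymptotic to a power. We obtain no estimate of the cost of the control.

### The idea

Coron, Krieger and Xiang [CKX], following [CX], join steady wave maps in a time independent of their size. They transport the solution along geodesics of the target, where the equation becomes linear, and they glue solutions inside the region where the force is arbitrary. They do not study (1).

Our proof for (1) also has a linear regime and a gluing step. The linear regime is supplied by very high-frequency waves along geodesics of the domain. As in Coron's return method [C], these waves start from zero and return to zero: they are emitted and absorbed in $\omega$. If they are tall and sparse, their average effect through $f$ is an additive force outside $\omega$.

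Such a force can in turn modulate a new family of waves along its path. By iteration we obtain every force supported near a hypersurface separating $t=0$ from $t=T$. We then glue a forward and a backward trajectory across this hypersurface.

Enlarging the set of forces step by step is an idea of Agrachev and Sarychev [AS]. Sparse oscillations are familiar from convex integration [BV], and weights produced by products of Gaussian beams from inverse problems [FO]. Schauder's theorem is used for semilinear control in [Z].

## 2. Notation and standard facts

Let $Q=(0,T)\times M$, $P=\partial_t^2-\Delta$ and $\Phi(u)=Pu+f(u)$. Set
$$
\mathcal Y=L^1(0,T;L^2),\qquad \mathcal Z=L^p(0,T;L^{2p}),\qquad \mathcal U=L^2((0,T)\times\omega)\subset\mathcal Y .
$$
We write $y\equiv y'$ if $y-y'\in\mathcal U$. Let $\mathcal X$ be the space of $u\in C([0,T];H^1_0)\cap C^1([0,T];L^2)$ with $Pu\in\mathcal Y$, normed by $\|u[0]\|_{\mathcal H}+\|Pu\|_{\mathcal Y}$. Let
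$$\mathcal X_0=\{u\in\mathcal X:u[0]=u[T]=0\}.$$

**(S1) Linear control** [BLR]. Under (GCC), the linear equation is exactly controllable in $\mathcal H$ with controls in $\mathcal U$. Taking the control of minimal norm gives a bounded linear operator $S:\mathcal Y\to\mathcal X_0$ with $PSy\equiv y$.

**(S2) Strichartz estimates.** The space $\mathcal X$ embeds in $L^q(0,T;L^{2q})$ for all finite $q\in[1,p_d]$. For $d=3,4$ see [BSS, Theorem 1.1] and, without boundary, [K]. In the other dimensions this is Sobolev's embedding.

By Rellich's theorem and interpolation, the embedding $\mathcal X\subset\mathcal Z$ is compact. By Hölder's inequality, $f:\mathcal Z\to\mathcal Y$ is Lipschitz on bounded sets. The usual contraction argument gives local well-posedness, with existence time depending only on the norms of the data and force. A solution on a compact interval persists under small $L^1L^2$ perturbations of the force, with Lipschitz dependence.

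**(S3) Rays.** The position at time $t$ of the ray issued from $(x,\xi)\in SM$ is continuous in $(t,x,\xi)$ [H, §24.3]. Call a ray *regular* if it meets $\partial M$ only transversally, and only finitely often in bounded time. Almost every ray is regular, and the flow preserves Liouville measure [CFS, Ch. 6], [SV, §1.3].

**(S4) Quadratic Hamiltonians** [R], [CR, Ch. 3]. Let $K(t)$ be a smooth real symmetric matrix. If $H$ is initially symmetric with $\operatorname{Im}H>0$, the solution of $H'+H^2+K=0$ is global and keeps these properties. A Schrödinger equation with potential $K(t)Y\cdot Y$ has a unitary propagator on $L^2$. This propagator preserves the Schwartz space, on which it depends smoothly on time and on parameters.

We assume (GCC) and (F) until the proof of Proposition 3.

## 3. Virtual forces and gluing

A map is called *compact* if it is continuous and has relatively compact range.

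**Definition.** A function $m\in\mathcal Y$ is a *virtual force* if, for every bounded $\mathcal B\subset\mathcal X$ and every $\varepsilon>0$, there are a bounded continuous map $V:\mathcal B\times[-1,1]\to\mathcal X_0$ and a compact map $E:\mathcal B\times[-1,1]\to\mathcal Y$ such that
$$
\Phi(v+V(v,c))\equiv\Phi(v)+c\,m+E(v,c),\qquad \|E(v,c)\|_{\mathcal Y}\le\varepsilon .
$$
Let $\mathcal V$ be the set of virtual forces.

**Lemma 4.** *(a) $\mathcal V$ is a closed linear subspace of $\mathcal Y$ containing $\mathcal U$.*

*(b) Let $\mathcal A$ be a metric space, let $v:\mathcal A\to\mathcal X$ be bounded and continuous, and let $k:\mathcal A\to\mathcal V$ be compact. For every $\varepsilon>0$ there are a bounded continuous $V:\mathcal A\to\mathcal X_0$ and a compact $E:\mathcal A\to\mathcal Y$ with*
$$\Phi(v+V)\equiv\Phi(v)+k+E,\qquad \|E\|_{\mathcal Y}\le\varepsilon .$$

*Proof.* Let $m_1,\dots,m_N\in\mathcal V$. Apply the definition to $m_1$ on $\mathcal B$, obtaining $V_1$. Then apply it to $m_2$ on the bounded set $\{v+V_1(v,c)\}$, and so on. The composition adds $\sum c_jm_j$ to $\Phi(v)$, continuously in $v$ and in $(c_j)\in[-1,1]^N$, with an arbitrarily small compact error. Hence $\mathcal V$ is a linear space.

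It is closed, because a term $c(m-m')$ with $m-m'$ small can be included in $E$. It contains $\mathcal U$, by taking $V=E=0$.

For (b), take a finite $\varepsilon/2$-net $m_1,\dots,m_N$ in the range of $k$. A partition of unity gives continuous $c_j:\mathcal A\to[0,1]$ with $\|k-\sum c_jm_j\|_{\mathcal Y}\le\varepsilon/2$. This difference is a compact map, and the first paragraph applies. ∎

**Proposition 5 (gluing).** *Let $\tau\in C^\infty(M)$ and $\delta>0$ satisfy $0\le T_-<\tau-\delta$ and $\tau+\delta<T_+\le T$. Suppose that every element of $\mathcal Y$ vanishing outside*
$$\Sigma=\{(t,x):|t-\tau(x)|\le\delta\}$$
*is virtual. Suppose also that there are trajectories on $[0,T_+]$ starting at $U_0$ and on $[T_-,T]$ ending at $U_1$. Then a trajectory on $[0,T]$ joins $U_0$ to $U_1$.*

*Proof.* Let $g^+$ and $g^-$ be the two controls. Let $\mathcal A$ be the closed ball of radius $\rho$ about $0$ in $\mathcal Y$. For $y\in\mathcal A$, solve
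$$\Phi(u_y^\pm)=g^\pm+PSy,\qquad u_y^+[0]=U_0,\quad u_y^-[T]=U_1,$$
on the respective intervals. By (S2), for small $\rho$ these solutions exist and are bounded and continuous in $y$.

Choose a smooth $\chi$ equal to $1$ for $t\le\tau-\delta$ and to $0$ for $t\ge\tau+\delta$. Put $v(y)=\chi u_y^++(1-\chi)u_y^-\in\mathcal X$. Then $\Phi(v(y))\equiv y+k(y)$, where
$$
k(y)=[P,\chi](u_y^+-u_y^-)+f(v(y))-\chi f(u_y^+)-(1-\chi)f(u_y^-).
$$
This function vanishes outside $\Sigma$, so $k(y)\in\mathcal V$.

The map $k$ is compact. For the terms containing $f$, this follows from (S2). For the commutator, put $z_y^\pm=u_y^\pm-Sy$. These functions have fixed Cauchy data and solve $Pz_y^\pm=g^\pm-f(u_y^\pm)$. They therefore range in compact subsets of $C_tH^1_0\cap C^1_tL^2$. Finally, $u_y^+-u_y^-=z_y^+-z_y^-$ and $[P,\chi]$ has order one.

Apply Lemma 4(b) to $-k$ with $\varepsilon=\rho$. We get
$$\Phi(v(y)+V(y))\equiv y+E(y),$$
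where $-E$ is a compact map of $\mathcal A$ into itself. By Schauder's theorem, $y+E(y)=0$ for some $y$. Then $v(y)+V(y)$ is the required trajectory. ∎

## 4. Sparse waves produce virtual forces

**Lemma 6.** *Let $m\in L^\infty(Q)$. Suppose there is $C_0$ such that, for every $\varepsilon>0$, there are sequences $W_n\in\mathcal X_0$ and $R_n\in L^2(Q)$ with these properties:*

* *$W_n$ is bounded in $L^{2p}(Q)$, $PW_n-R_n\in\mathcal V$, and $R_n\rightharpoonup0$ in $L^2(Q)$.*
* *$|W_n|$, $|W_n|^p$ and $G(W_n)$ have weak $L^2$ limits $m_1,m_2,m_3$ satisfying $m_1\le\varepsilon$, $m_2\le C_0$ and $|m_3-m|\le\varepsilon$ almost everywhere.*

*Then $m\in\mathcal V$.*

*Proof.* For every $\delta>0$ there is $C_\delta$ such that, for all real $v,w$,
$$
|f(v+w)-f(v)-\kappa G(w)|\le\delta|w|^p+C_\delta(1+|v|^{p-1})|w|. \tag{2}
$$
Indeed, if $|w|\ge L(1+|v|)$ with $L$ large, the limit in (F) bounds the left side by $\delta|w|^p$. Otherwise use the bound on $f'$.

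Fix $\varepsilon$ and the corresponding sequences. For $v\in\mathcal Z$ and $|b|\le1$, put
$$D_n(v,b)=f(v+bW_n)-f(v)+bR_n .$$
These maps into $\mathcal Y$ are Lipschitz on bounded sets, uniformly in $n$. For $v\in L^\infty(Q)$, the sequence $D_n(v,b)$ is bounded in $L^2(Q)$.

Pass to a subsequence that converges weakly for a countable dense set of pairs $(v,b)$ with $v$ bounded. The limit extends to a map $D:\mathcal Z\times[-1,1]\to\mathcal Y$ that is Lipschitz on bounded sets. Since $S$ is a compact operator from $\mathcal Y$ to $\mathcal Z$, equicontinuity gives
$$
S(D_n-D)\to0\ \text{ in }\mathcal Z,\quad\text{uniformly on compact subsets of }\mathcal Z\times[-1,1]. \tag{3}
$$
Taking weak limits in (2), and then using density, gives
$$
\|D(v,b)-\kappa G(b)m\|_{\mathcal Y}\le C\delta+C_\delta'\,\varepsilon\,(1+\|v\|_{\mathcal Z}^p), \tag{4}
$$
with constants independent of $\varepsilon$.

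Let $\mathcal B\subset\mathcal X$ be bounded. It is relatively compact in $\mathcal Z$. Define
$$V_n(v,b)=bW_n-S(D_n-D)(v,b)\in\mathcal X_0 .$$
For fixed $n$, this map is bounded and continuous on $\mathcal B\times[-1,1]$. Since $PSy\equiv y$,
$$
\Phi(v+V_n)\equiv\Phi(v)+D(v,b)+b(PW_n-R_n)+\big[f(v+V_n)-f(v+bW_n)\big].
$$

Choose $\delta$, and then $\varepsilon$, to make (4) as small as we wish on $\mathcal B$. Next use (3) to choose $n$ so that the bracket is uniformly as small as we wish. Both errors are continuous on $\mathcal Z\times[-1,1]$, hence compact on $\mathcal B\times[-1,1]$. Finally, remove $b(PW_n-R_n)$ by Lemma 4(b). Setting $c=G(b)$ shows that $\kappa m\in\mathcal V$. ∎

We construct $W_n$ as a sum of independent random packets. This gives uniform moment bounds even where rays focus.

**Lemma 7.** *For small $h>0$, let $\Psi_h,R_h,e_h$ be jointly measurable real random functions on $Q$. Assume the following, with a deterministic constant $C$.*

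*(a) $\Psi_h\in\mathcal X_0$, $P\Psi_h-R_h\in\mathcal V$, and $\mathbb ER_h=0$.*

*(b) $|\Psi_h|+|R_h|\le Ce_h$, $\ 0\le e_h\le1$, $\ \int_Qe_h\le Ch^d$, and $\sup_Q\mathbb Ee_h\le Ch^d$.*

*(c) $h^{-d}\,\mathbb EG(\Psi_h)\to m$ in distributions as $h\to0$.*

*Then $m\in\mathcal V$.*

*Proof.* By (b), the functions in (c) are uniformly bounded. So $m\in L^\infty(Q)$ and the convergence is weak-$*$.

Fix $\mu\in(0,1)$ and put $N=\lfloor\mu h^{-d}\rfloor$. Take independent copies $(\Psi_{h,i},R_{h,i},e_{h,i})$, and set
$$X_j=\sum_{i\le j}\Psi_{h,i},\qquad R=\sum_{i\le N}R_{h,i}.$$

*Moments.* For an integer $k\ge1$, expand the $k$-th power and group equal indices. Since $e_h\le1$,
$$\mathbb E\Big(\sum_ie_{h,i}\Big)^k\le C_k\sum_{j=1}^k(Nh^d)^j\le C_k'\mu .$$
Thus, pointwise on $Q$, for every real $q\ge1$ and every $j\le N$,
$$
\mathbb E|X_j|^q+\mathbb E|R|^q\le C_q\,\mu. \tag{5}
$$

*The mean.* For $b$ in a fixed bounded interval and any $\delta>0$,
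$$
|G(a+b)-G(a)-G(b)|=\Big|\int_0^b\big(G'(a+s)-G'(s)\big)ds\Big|\le|b|\,(\delta+C_\delta|a|^p).
$$
Take $a=X_{j-1}$ and $b=\Psi_{h,j}$, and sum over $j$. Independence and (5) give
$$
|\mathbb EG(X_N)-N\,\mathbb EG(\Psi_h)|\le C\mu(\delta+C_\delta\mu). \tag{6}
$$

*Fluctuations.* The Efron–Stein inequality [BLM, Theorem 3.1] says that $\operatorname{Var}Z\le\sum_i\mathbb E(Z-Z_i)^2$ if $Z$ is a function of independent variables and $Z_i$ does not depend on the $i$-th one. Let $F$ be one of $|\cdot|$, $|\cdot|^p$, $G$, and let $\varphi$ be bounded. Deleting one packet at a time gives
$$
\begin{aligned}
\operatorname{Var}\int_Q\varphi F(X_N)
&\le C_\varphi N\,\mathbb E\Big(\int_Qe_{h,N}(1+|X_{N-1}|^p)\Big)^2\\
&\le C_\varphi Nh^d\int_Q\mathbb Ee_{h,N}\;\mathbb E(1+|X_{N-1}|^p)^2\le C_\varphi h^d .
\end{aligned}
$$
Since the $R_{h,i}$ are independent and centred, also $\mathbb E\big(\int\varphi R\big)^2\le C_\varphi h^d$.

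*Choice of an outcome.* Choose $h_n$ with $\sum h_n^d<\infty$, along which the three functions $\mathbb EF(X_N)$ converge weakly. Almost surely, the above fluctuations tend to zero for a countable $L^2$-dense family of $\varphi$. By (5) and Fatou's lemma, almost surely $\|X_N\|_{L^{2p}}+\|R\|_{L^2}$ is bounded along a subsequence. Fix such an outcome and subsequence.

Put $W_n=\mu^{-1/p}X_N$ and $R_n=\mu^{-1/p}R$. These satisfy the first condition of Lemma 6. By (5), (6) and (c), the weak limits obey
$$m_1\le C\mu^{1-1/p},\qquad m_2\le C,\qquad |m_3-m|\le C(\delta+C_\delta\mu).$$
Taking $\delta$ small and then $\mu$ small gives the second condition. ∎

## 5. Wave packets along a ray

In this section and the next, fix a regular ray $\gamma_0$ on $J=[t_1,t_2]\subset(0,T)$ with both endpoints in $\omega\setminus\partial M$. Let $\Gamma$ be a small open neighbourhood of $\gamma_0$ in the space of rays. We identify $\Gamma$ with an open subset of $SM$ at time $t_1$, with Liouville measure $d\gamma$.

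All constructions below are smooth in $\gamma$, and all estimates are uniform for $\gamma$ in compact subsets of $\Gamma$. When $d=1$, the transverse variables and matrices are absent.

### 5.1. Coordinates

Embed $M$ in a closed Riemannian manifold of the same dimension. The reflection times of $\gamma\in\Gamma$ are smooth functions of $\gamma$, and they divide $\gamma$ into legs. Extend the $j$-th leg as a geodesic to a fixed compact interval $J_j\subset J$ that slightly overshoots its reflection times. The added pieces lie outside $M$.

A function of $(\gamma,t)$ is *piecewise smooth* if it is given on the $j$-th leg by a smooth function on $\Gamma\times J_j$, for each $j$.

On each extended leg use Fermi coordinates $(s,y)\in\mathbb R\times\mathbb R^{d-1}$, in which the leg is $t\mapsto(t,0)$. The inverse metric is Euclidean up to $O(|y|^2)$, and
$$\mathsf g^{ss}=1+K(s)y\cdot y+O(|y|^3)$$
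with $K$ real and symmetric.

Choose the parallel frames on consecutive legs to be mirror images at the reflection time $t_*$. Mark outgoing quantities with a tilde. By transversality, $y$ is a local coordinate on $\partial M$. The differentials of $(s,y)$ and $(\tilde s,\tilde y)$ agree on $T\partial M$ at the reflection point. Hence there is a real symmetric matrix $\Lambda$ such that
$$
\tilde s=s+\tfrac12\Lambda y\cdot y+O(|y|^3),\qquad \tilde y=y+O(|y|^2)\qquad\text{on }\partial M. \tag{7}
$$

Define a piecewise smooth matrix $H=B+iA$, with $A,B$ real, and a piecewise smooth scalar $a\ne0$ by
$$
H'+H^2+K=0,\qquad a'=-\tfrac12(\operatorname{tr}H)a,\qquad H(t_1)=iI,\quad a(t_1)=1,
$$
with $\tilde H=H-\Lambda$ and $\tilde a=-a$ at reflections. Then $A>0$ by (S4). From $A'=-AB-BA$ we get
$$
(\det A)^{1/2}=|a|^2. \tag{8}
$$

### 5.2. Packets

A *profile* is a piecewise smooth function of $(\gamma,t)$ with values in the Schwartz functions of $(r,Y)\in\mathbb R\times\mathbb R^{d-1}$. For $k\in\{1,2\}$ and a profile $U$, define on $J\times M$
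$$
[U]_k=\sum_{\text{legs}}\chi_0(s-t,y)\,e^{ik(s-t)/h^2}\,U\Big(t,\frac{s-t}h,\frac yh\Big).
$$
The $j$-th term is zero for $t\notin J_j$. The fixed cutoff $\chi_0$ equals $1$ near the origin. We take its support so small that each tube meets $\partial M$ only near its reflections, has left $M$ at the ends of the overshoots, and lies in $\omega$ for $t$ near $t_1$ and $t_2$. In particular, $[U]_k$ is smooth.

Put
$$e_h(t,x)=\big(1+\operatorname{dist}(x,\gamma(t))/h\big)^{-d-1}\quad(t\in J),$$
and $e_h=0$ for $t\notin J$. Then $|[U]_k|\le Ce_h$. On an overshoot this uses transversality: the extended leg is at distance at least $c|t-t_*|$ from $M$, and at most $2|t-t_*|$ from $\gamma(t)$.

Let
$$L_k=-2ik\,\partial_t-\Delta_Y+k^2K(t)Y\cdot Y .$$
The *reflection condition* for a profile is
$$
\tilde U(t_*)=-e^{-ik\Lambda Y\cdot Y/2}\,U(t_*). \tag{9}
$$
Fix a nonzero function $\phi\ge0$ in $C_c^\infty(\mathbb R)$. Direct substitution shows that
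$$\psi_k=a(t)\,\phi(r)\,e^{ikH(t)Y\cdot Y/2}$$
satisfies $L_k\psi_k=0$ and (9).

**Lemma 8.** *Let $F_h=F_0+hF_1+O(h^2)$ be profiles, with remainder measured in every Schwartz seminorm. Let the profile $U$ satisfy $L_kU=F_0$ and (9). Then there is a smooth function $\Psi$ on $J\times M$, vanishing on $J\times\partial M$, such that*
$$|\Psi-[U]_k|\le Ch\,e_h,\qquad |P\Psi-h^{-2}[F_h]_k|\le Ce_h .$$

*Proof.* On profiles, $\partial_s$ acts as $D=ikh^{-2}+h^{-1}\partial_r$, while $\partial_t$ acts as $\partial_t-D$. Thus $\partial_t^2-\partial_s^2$ acts as $\partial_t^2-2D\partial_t$. The first-order coefficients of $\Delta$ are $O(|y|)$. Taylor expansion of the coefficients at $(s,y)=(t+hr,hY)$ gives, for any profile $V$,
$$
h^2P[V]_k=[L_kV+hL_k'V]_k+O(h^2e_h). \tag{10}
$$
Here $L_k'$ is a differential operator with coefficients polynomial in $(r,Y)$.

By (S4), we can solve $L_kU^\flat=F_1-L_k'U$ on each leg, with any Schwartz initial value. Then $[U+hU^\flat]_k$ satisfies both required estimates. We choose the initial values successively to handle the boundary.

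Near a reflection, use the incoming variables $(r,Y)$ as coordinates on $J\times\partial M$. In these variables, $t-t_*$ is a smooth function of $(hr,hY)$ vanishing at the origin. By (7), the functions
$$(\tilde s-s)/h^2,\qquad \tilde r=(\tilde s-t)/h,\qquad \tilde Y=\tilde y/h$$
are smooth up to $h=0$, with polynomially bounded derivatives. Their values at $h=0$ are $\frac12\Lambda Y\cdot Y$, $r$ and $Y$. Moreover, $|(\tilde r,\tilde Y)|$ is comparable to $|(r,Y)|$ on the supports of the cutoffs.

The trace of $[U+hU^\flat]_k$ is therefore
$$e^{ik(s-t)/h^2}\,(b_0+hb_1+h^2b_{2,h})(r,Y),$$
with $b_{2,h}$ bounded in the Schwartz space. Condition (9) says that $b_0=0$. The coefficient $b_1$ equals $e^{ik\Lambda Y\cdot Y/2}\tilde U^\flat(t_*)$ plus a Schwartz function that is already determined. Choose $\tilde U^\flat(t_*)$ so that $b_1=0$.

Remove the remaining trace by subtracting
$$h^2\chi_*(t)\,e^{ik(s-t)/h^2}\,b_{2,h}\big((s-t)/h,\,y/h\big),$$
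where $\chi_*$ is supported near $t_*$ and equals $1$ on the support of this trace. The correction is $O(h^2e_h)$. By the computation leading to (10), its image under $P$ is $O(e_h)$. ∎

### 5.3. Forces carried by rays

For a bounded measurable function $w$ on $\Gamma\times J$, define $\pi w$ on $Q$ by
$$\int_Q\varphi\,\pi w=\int_\Gamma\int_J\varphi(t,\gamma(t))\,w(\gamma,t)\,dt\,d\gamma .$$
By invariance of Liouville measure,
$$
\pi w(t,x)=\int_{S_xM}w(\gamma_{t,x,\xi},t)\,d\xi,\qquad \|\pi w\|_\infty\le C\|w\|_\infty. \tag{11}
$$
Here $\gamma_{t,x,\xi}$ is the ray with position $x$ and velocity $\xi$ at time $t$, and $w$ is extended by zero.

The next lemma shows that an oscillating superposition of such forces drives the packet $\psi_2$.

**Lemma 9.** *Let $w$ be a piecewise smooth complex function and let $\nu\ge1$. For $\gamma\in\Gamma$ and small $h$, there is $c_{h,\gamma}\in C_c(\Gamma;\mathbb C)$ such that*
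$$\pi(c_{h,\gamma}w)=h^{-2}[F_h^\nu]_2 ,$$
*where the packet is centred on $\gamma$. The profile $F_h^\nu$ is smooth up to $h=0$ and is supported in a compact set of $(r,Y)$ independent of $h$. As $\nu\to\infty$,*
$$F_0^\nu\to-4i\,w\,\bar a\,\psi_2\quad\text{in }L^2(\mathbb R^d),$$
*locally uniformly in $(\gamma,t)$.*

*Proof.* Let $\gamma'$ be a ray at distance $\epsilon$ from $\gamma$. On each extended leg, write its position and momentum as $(s,y,\sigma,\eta)$ in the Fermi coordinates of $\gamma$. For each fixed $t$, the triple $(s-t,y,\eta)$ is a coordinate system on $\Gamma$ centred at $\gamma$. Define
$$
\zeta=s-t+\tfrac12y\cdot\eta,\qquad
q=\tfrac12\big(Ay\cdot y+A^{-1}(\eta-By)\cdot(\eta-By)\big).
$$
We claim that both are conserved along $\gamma'$ up to $O(\epsilon^3)$.

Hamilton's equations and the unit-speed condition give $\sigma=1+O(\epsilon^2)$ and
$$
\dot y=\eta+O(\epsilon^2),\qquad \dot\eta=-Ky+O(\epsilon^2),\qquad
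\dot s=1+\tfrac12(Ky\cdot y-|\eta|^2)+O(\epsilon^3).
$$
Thus $\dot\zeta=O(\epsilon^3)$. Put $z=\eta-Hy$, so that $q=\frac12A^{-1}z\cdot\bar z$. We have $\dot z=-Hz+O(\epsilon^2)$ and $(A^{-1})'=BA^{-1}+A^{-1}B$. Hence $\dot q=O(\epsilon^3)$.

The reflection of $\gamma'$ occurs at a time $t_*+O(\epsilon)$. It preserves the restriction of the covector $\sigma\,ds+\eta\cdot dy$ to $T\partial M$. By (7), this gives $\tilde\eta=\eta-\Lambda y+O(\epsilon^2)$. Together with (7) and $\tilde H=H-\Lambda$, it shows that the jumps of $\zeta$ and $q$ are $O(\epsilon^3)$. The claim follows.

Let $\zeta_1,q_1$ be the values at time $t_1$. Choose $\chi_1\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$, and let $C_*=-4i(2\pi)^{-(d-1)/2}$. For $\gamma'$ near $\gamma$, set
$$
c_{h,\gamma}(\gamma')=C_*h^{-d-1}\,e^{(2i\zeta_1-q_1)/h^2}\,\phi(\zeta_1/h)\,\chi_1\big(q_1/(\nu h^2)\big).
$$
This function is supported within distance $C_\nu h$ of $\gamma$. Extend it by zero.

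Evaluate (11) leg by leg. Since the overshoots lie outside $M$, an extended leg through a point of $M$ is an actual leg there. Substitute $(s-t,y,\eta)=h(r,Y,\Theta)$. Then $d\xi=h^{d-1}(1+O(h))\,d\Theta$, and the claim gives
$$
\zeta_1=s-t+\tfrac{h^2}2\,Y\cdot\Theta+O(h^3),\qquad q_1=h^2q(t;Y,\Theta)+O(h^3).
$$
Each remainder is the indicated power of $h$ times a smooth function, and $(r,Y,\Theta)$ stays in a fixed compact set. This gives the stated form, with
$$
F_0^\nu=C_*\,w(\gamma,t)\,\phi(r)\int e^{iY\cdot\Theta-q}\,\chi_1(q/\nu)\,d\Theta .
$$
Finally, (8) and Gaussian integration give
$$\int e^{iY\cdot\Theta-q}\,d\Theta=(2\pi)^{(d-1)/2}\,|a|^2\,e^{iHY\cdot Y}.$$
Since $q$ is uniformly positive definite in $(Y,\Theta)$, the asserted convergence follows. ∎

## 6. All forces near the ray are virtual

Let $\mathcal W$ be the set of locally bounded measurable $w:\Gamma\times J\to\mathbb C$ such that
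$$\pi(cw)\in\mathcal V+i\mathcal V\qquad\text{for all }c\in C_c(\Gamma;\mathbb C).$$
It is a complex vector space, stable under conjugation and under multiplication by continuous functions of $\gamma$. By (11) and Lemma 4, it is closed under locally uniform limits.

**Lemma 10.** *Let $w\in\mathcal W$ be piecewise smooth, let $\beta_0\in\mathbb C$, and put*
$$\beta(\gamma,t)=\beta_0+\int_{t_1}^t(w\bar a)(\gamma,t')\,dt' .$$
*Then $|a|^{p-3}\bar a\,\beta\in\mathcal W$.*

*Proof.* Fix $\nu\ge1$ and $\alpha\in(0,1)$, and take $F_h^\nu$ from Lemma 9. Let $U^\nu$ solve $L_2U^\nu=F_0^\nu$ and (9), with $U^\nu(t_1)=\beta_0\psi_2(t_1)$. Lemma 8 gives two functions:

* $\Psi^{(1)}$, with $k=1$, profile $\psi_1$ and source zero;
* $\Psi^{(2)}$, with $k=2$, profile $U^\nu$ and source $\pi(c_{h,\gamma}w)$.

Choose $\chi\in C_c^\infty((t_1,t_2);[0,1])$ equal to $1$ except near the endpoints, where the tubes lie in $\omega$. Let $c\ge0$ in $C_c(\Gamma)$ have integral $1$. Choose $\gamma$ at random with law $c\,d\gamma$, and independently choose $\theta$ uniformly in $[0,2\pi]$. Set
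$$
\begin{aligned}
\Psi_h&=\chi\operatorname{Re}\big(e^{i\theta}\Psi^{(1)}+\alpha e^{2i\theta}\Psi^{(2)}\big),\\
R_h&=\chi\operatorname{Re}\big(e^{i\theta}P\Psi^{(1)}+\alpha e^{2i\theta}(P\Psi^{(2)}-\pi(c_{h,\gamma}w))\big).
\end{aligned}
$$

We check the hypotheses of Lemma 7. Clearly $\Psi_h\in\mathcal X_0$ and $\mathbb ER_h=0$. Since $w\in\mathcal W$,
$$P\Psi_h-R_h\equiv\alpha\operatorname{Re}\big(e^{2i\theta}\pi(c_{h,\gamma}w)\big)\in\mathcal V .$$
This is (a). Hypothesis (b) follows from Lemma 8 and from (11), which shows that the law of $\gamma(t)$ has a density bounded uniformly in $t$.

For (c), replace the packets by their leading terms. The resulting error in $h^{-d}\int|G(\Psi_h)-G(\text{leading term})|$ is $O(h)$. Fix $\gamma$ and a time $t$ that is not a reflection time. Only one leg contributes as $h\to0$. Substitute $(s-t,y)=h(r,Y)$, and absorb the phase $(s-t)/h^2$ into $\theta$. Dominated convergence gives
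$$
h^{-d}\,\mathbb EG(\Psi_h)\to\pi(c\chi^pw_{\alpha,\nu}),\qquad
w_{\alpha,\nu}=\int_{\mathbb R^d}\Big\langle G\big(\operatorname{Re}(e^{i\theta}\psi_1+\alpha e^{2i\theta}U^\nu)\big)\Big\rangle\,dr\,dY,
$$
where $\langle\cdot\rangle$ is the average in $\theta$.

By Lemma 7, this limit is virtual. Removing $\chi^p$ changes it by an element of $\mathcal U$. The functions $c$ considered span $C_c(\Gamma;\mathbb C)$, so $w_{\alpha,\nu}\in\mathcal W$.

Since $G$ is odd, $w_{0,\nu}=0$. Since $G$ is $C^1$, as $\alpha\to0$ we have, locally uniformly,
$$
\frac{w_{\alpha,\nu}}\alpha\to c_p\operatorname{Re}\int|\psi_1|^{p-3}\,\overline{\psi_1}^{\,2}\,U^\nu\,dr\,dY,
\qquad c_p=p\,\big\langle|\cos\theta|^{p-1}\cos2\theta\big\rangle .
$$
The integrand is understood to vanish where $\psi_1=0$. Because $p>1$,
$$c_p=\frac{2p}\pi\int_0^{\pi/4}(\cos^{p-1}\theta-\sin^{p-1}\theta)\cos2\theta\,d\theta>0 .$$

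The profile $\beta\psi_2$ satisfies (9) and $L_2(\beta\psi_2)=-4iw\bar a\psi_2$. Lemma 9 and unitarity therefore give $U^\nu\to\beta\psi_2$ in $L^2$, locally uniformly in $(\gamma,t)$. By (8),
$$
\int|\psi_1|^{p-3}\overline{\psi_1}^{\,2}\psi_2
=|a|^{p-1}\bar a\int\phi(r)^p\,e^{-(p+1)AY\cdot Y/2}\,dr\,dY
=C\,|a|^{p-3}\bar a,
$$
with a constant $C>0$. Hence $\operatorname{Re}(|a|^{p-3}\bar a\beta)\in\mathcal W$. Replacing $(w,\beta_0)$ by $(iw,i\beta_0)$ gives the imaginary part. ∎

**Proposition 11.** *Let $t_0\in(t_1,t_2)$ with $\gamma_0(t_0)\notin\partial M$. Then $(t_0,\gamma_0(t_0))$ has an open neighbourhood $O$ such that $C_c(O)\subset\mathcal V$.*

*Proof.* Put $\ell(\gamma,t)=\int_{t_1}^t|a|^{p-1}dt'$. We claim that
$$w_n=|a|^{p-3}a\,\ell^{\,n}\in\mathcal W\qquad\text{for all }n\ge0 .$$
Lemma 10 with $w=0$ and $\beta_0=1$ gives $\overline{w_0}\in\mathcal W$. With $w=w_n$ and $\beta_0=0$, we have $\beta=\ell^{n+1}/(n+1)$, so $\overline{w_{n+1}}\in\mathcal W$. The claim follows by conjugation and induction.

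The function $\ell$ is continuous and strictly increasing in $t$. By the Stone–Weierstrass theorem, polynomials in $\ell$ with coefficients in $C(\Gamma)$ are locally uniformly dense in $C(\Gamma\times J)$. Since $a\ne0$, the space $\mathcal W$ contains every continuous $w$ that is compactly supported away from the reflection times. For such real $w$, we have $\pi w\in\mathcal V$.

Take such a $w\ge0$, supported near $(\gamma_0,t_0)$ and positive there. By (11), $\pi w$ is continuous and positive on a neighbourhood $O$ of $(t_0,\gamma_0(t_0))$. For $\varphi\in C_c(O)$, put
$$w'(\gamma,t)=w(\gamma,t)\,\frac{\varphi}{\pi w}(t,\gamma(t)).$$
Then $\varphi=\pi w'\in\mathcal V$. ∎

## 7. Proofs of the main results

**Lemma 12.** *There is a smooth function $\tau:M\to(0,T)$ such that, for all small $\delta$, every element of $\mathcal Y$ vanishing outside $\{|t-\tau(x)|\le\delta\}$ is virtual. If $d\ge2$, one can take $\tau=T/2$.*

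*Proof.* Let $\lambda(x,\xi)$ be the infimum of the positive times at which the ray issued from $(x,\xi)$ lies in $\omega$. By (S3), $\lambda$ is upper semicontinuous. We have
$$\lambda(x,\xi)+\lambda(x,-\xi)<T .$$
Indeed, both terms vanish if $x\in\omega$. Otherwise the ray avoids $\omega$ on $[-\lambda(x,-\xi),\lambda(x,\xi)]$, and (GCC) applies.

The set
$$\mathcal O=\{(t,x,\xi):\lambda(x,-\xi)<t<T-\lambda(x,\xi)\}$$
is open, and so is its projection $\mathcal O'\subset Q$. We show that $\mathcal O'$ contains the graph of a smooth function $\tau$.

Suppose $d\ge2$ and fix $x$. The open set $\{\xi:\lambda(x,\xi)<T/2\}$ and its antipodal image cover the connected sphere $S_xM$. They therefore intersect, so $(T/2,x)\in\mathcal O'$.

Suppose $d=1$. Choose a continuous unit vector field $\xi(x)$. The set $\{(t,x):(t,x,\xi(x))\in\mathcal O\}$ is open, and its fibres over $M$ are nonempty intervals. A partition of unity gives a smooth section $\tau$.

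In both cases, compactness gives $\{|t-\tau(x)|\le\delta\}\subset\mathcal O'$ for small $\delta$.

Let $\mathcal G$ be the union of the open sets $O$ with $C_c(O)\subset\mathcal V$. By partitions of unity and the closedness of $\mathcal V$, every element of $\mathcal Y$ vanishing almost everywhere outside $\mathcal G$ is virtual. It remains to show that $\mathcal O'\setminus\mathcal G$ is null.

By (S3) and Fubini's theorem, for almost every interior point $x$ the regular directions are dense in $S_xM$. Take such an $x$ and any $t$ with $(t,x)\in\mathcal O'$. Choose a regular direction $\xi$ with $(t,x,\xi)\in\mathcal O$. The ray $\gamma_{t,x,\xi}$ lies in $\omega$ at some times $t_1\in(0,t)$ and $t_2\in(t,T)$. After a small change, these are not reflection times. Proposition 11 gives $(t,x)\in\mathcal G$. ∎

**Proof of Theorem 1.** Clearly (i) implies (ii) and (iii). If (ii) holds, apply Lemma 12 and Proposition 5 with $T_-=0$ and $T_+=T$.

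If $d\ge2$ and (iii) holds, extend the two trajectories slightly across $T/2$ with zero control. Then apply the same two results with $\tau=T/2$ and $\delta$ small. ∎

**Proof of Corollary 2.** If $\kappa>0$, the primitive of $f$ is bounded below. Conservation of energy then bounds the $\mathcal H$ norm of an uncontrolled solution on bounded time intervals. By (S2), all uncontrolled solutions are global. In both cases of the corollary, condition (ii) thus holds with zero controls. ∎

**Proof of Proposition 3.** Let $\mathcal Lg$ be the state at time $T$ of the linear wave with zero initial data and force $g$. Let $\mathcal B_n$ be the closed ball of radius $n$ in $\mathcal U$. By Duhamel's formula and the compactness in (S2), the reachable set is contained in
$$\bigcup_n(\mathcal L\mathcal B_n+\mathcal K_n),$$
with each $\mathcal K_n\subset\mathcal H$ compact. Each set in the union is closed, since $\mathcal L\mathcal B_n$ is weakly compact.

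By (S3), some regular ray avoids $\overline\omega$ on $[0,T]$. Gaussian beams along it [R] give free waves $v_j$ of energy one with
$$v_j[T]\rightharpoonup0\ \text{ in }\mathcal H,\qquad \|\partial_tv_j\|_{L^2((0,T)\times\omega)}\to0 .$$
For the energy bilinear form, $\langle\mathcal Lg,v_j[T]\rangle=\int_Qg\,\partial_tv_j$. The functionals $\langle\cdot,v_j[T]\rangle$ therefore tend to zero uniformly on $\mathcal L\mathcal B_n+\mathcal K_n$, while their norms stay bounded below. So none of these closed sets contains a ball. ∎
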